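# Mean-field exponents in the ordered phase of the Ising model above four dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the nearest-neighbour Ising model on $\mathbb Z^d$, $d\ge5$, as $\beta\downarrow\beta_c$. In the plus state, the correlation length is of order $(\beta-\beta_c)^{-1/2}$, the susceptibility is of order $(\beta-\beta_c)^{-1}$, and the specific heat is bounded. The low-temperature exponents are therefore $\nu'=1/2$, $\gamma'=1$ and $\alpha'=0$. These results follow from two-sided bounds on the truncated two-point function in a full neighbourhood of the critical point.

## 1. Results

Let $\langle\cdot\rangle^+_{\beta,h}$ be the plus state for the weight $\exp(\beta\sum_{xy}\sigma_x\sigma_y+h\sum_x\sigma_x)$, where $h\ge0$ and the first sum is over nearest-neighbour edges. Put
$$M=\langle\sigma_0\rangle^+_{\beta,h},\qquad S(x)=\langle\sigma_0\sigma_x\rangle^+_{\beta,h}-M^2,\qquad \chi=\sum_xS(x),\qquad \xi^{-1}=-\lim_{n\to\infty}\tfrac1n\log S(ne_1),$$
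$$\ell=\ell(\beta,h)=\min\big(|\beta-\beta_c|^{-1/2},\,h^{-1/3}\big).$$
Write $|x|$ for the sup norm, $[x]=\max(1,|x|)$ and $G(x)=[x]^{2-d}$. The constants $c,C>0$, and those implicit in $\asymp$, depend only on $d$.

**Theorem 1.** *Let $d\ge5$. There is $\ell_0$ such that, whenever $\ell_0\le\ell(\beta,h)<\infty$,*
$$c\,G(x)\,e^{-C|x|/\ell}\le S(x)\le C\,G(x)\,e^{-c|x|/\ell}\qquad\text{for all }x\in\mathbb Z^d.$$

**Corollary 2.** *In the same range,*
$$\xi\asymp\ell,\qquad \chi\asymp\ell^2,\qquad \sum_{\text{edges }uv}\langle\sigma_0\sigma_{e_1};\sigma_u\sigma_v\rangle^+_{\beta,h}\asymp1 .$$
*In particular, at $h=0$ and as $\beta\downarrow\beta_c$, we have $\xi\asymp(\beta-\beta_c)^{-1/2}$ and $\chi\asymp(\beta-\beta_c)^{-1}$.*

### Previous results

For $\beta\le\beta_c$ and $d\ge5$, much is known.

- Sokal [S] bounded the specific heat, and Aizenman [A] proved $\gamma=1$.
- Duminil-Copin and Panis [DP] proved $\eta=0$ and $\nu=1/2$.
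- Panis [P] treated $\beta\le\beta_c$, $h\ge0$. He proved the upper bound of Theorem 1 there, and the lower bound for $|x|\le c\ell$. He deduced $c\ell/\log\ell\le\xi\le C\ell$ and conjectured $\xi\asymp\ell$. (His primed exponents refer to the field, whereas ours refer to $\beta>\beta_c$.)

For $\beta>\beta_c$ and $h=0$, the results are weaker.

- The order of the magnetisation was found in [AF, ABF]. With the GHS inequality, their results give the one-sided bound $\chi\ge c/(\beta-\beta_c)$.
- Finiteness of $\xi$ and $\chi$ for all $\beta>\beta_c$ and $d\ge3$ was proved by Duminil-Copin, Goswami and Raoufi [DGR]. New proofs appear in [GPPS] and [GLMX]. None of the three gives a rate as $\beta\downarrow\beta_c$.

**What is new** is Theorem 1 for $\beta>\beta_c$, above all at $h=0$. There I know of no earlier polynomial upper bound on $\xi$ in any dimension $d\ge3$. The theorem also removes the logarithm in [P], which is the easy part. We do not treat $d=4$.

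### Method

The starting point is an idea of van Engelenburg, Garban, Panis and Severo [EGPS]. To study scale $L$, they lower the inverse temperature to $\beta_c-CL^{-2}$, where [DP] gives decay, and pay for this with a magnetic field. They also cut random currents along stopped backbones.

We make the same exchange at $\beta=\beta_c+\varepsilon$, with $L=\varepsilon^{-1/2}$. It costs a factor $e^{C\varepsilon}$ per backbone step. At $h=0$ there is no field to pay with, so we use the infinite double-current cluster, whose density is $M^2\asymp\varepsilon$.

The difficulty is that a finite cluster depresses the magnetisation around itself, and so might shield itself from the infinite cluster. Gaussian domination, applied to a product of two Ising configurations, rules this out on large scales (Lemma 5). A backbone inequality transfers that information to the lattice scale (Lemma 6).

The coupling of double currents with the product field is known; see [HJK]. It was used, together with the opening of even edges, in the qualitative proof of [GLMX]. Lemma 8 is a variant of the coarse-graining in [GRS].

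## 2. Tools

Write $\Lambda_r(y)=\{w:|w-y|\le r\}$, $Gf=G*f$ and $(f,g)=\sum_wf(w)g(w)$. We use two elementary bounds:
$$\|Gg\|_\infty\le C\|g\|_1^{2/d}\quad(0\le g\le1),\qquad G1_{\Lambda_s(y)}(w)\le Cs^d(s+|w-y|)^{2-d}\quad(s\ge1).\tag{1}$$

### 2.1 Quoted results

The Griffiths and GHS inequalities are used freely. By GHS, $S(x)$ is nonincreasing in $h$. Put $S_n=S(ne_1)$.

**(F1)** [ABF, AF] For small $h,\varepsilon>0$, we have $M(\beta_c,h)\asymp h^{1/3}$ and $M(\beta_c+\varepsilon,0)\asymp\varepsilon^{1/2}$.

**(F2)** [DP, Remark 1.7] For $0<t<\beta_c$, we have $\langle\sigma_0\sigma_x\rangle_{\beta_c-t,0}\le CG(x)e^{-c\sqrt t|x|}$.

**(F3)** By [MM], $S_n$ is nonincreasing and $S_{d|x|}\le S(x)\le S_{|x|}$. Reflection positivity through sites and through bonds, applied to $\sigma-M$, shows that the positive sequence $S_n$ is log-convex. Hence $S_{n+1}/S_n$ increases to $e^{-1/\xi}$.

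**(F4)** Gaussian domination [FSS]. On an even torus, for any $h$ and any real function $\phi$, we have $\langle e^{(\Delta\phi,\sigma)}\rangle\le e^{(\phi,-\Delta\phi)/2\beta}$.

For finitely supported $\phi$, (F4) passes to $\mathbb Z^d$ when $h>0$, and then to the plus state as $h\downarrow0$. Let $g$ be finitely supported and let $P$ be the simple random walk kernel. Take $\phi=-\frac1{2d}\sum_{j<k}P^jg$, so that $\Delta\phi=g-P^kg$. The variable $(P^kg,\sigma-M)$ is bounded, and it tends to $0$ in $L^2$ because $S(x)\to0$. Letting $k\to\infty$ gives
$$\langle e^{(g,\sigma-M)}\rangle^+_{\beta,h}\le e^{(g,\Sigma g)/2},\qquad \Sigma=(-\beta\Delta)^{-1},\qquad 0\le\Sigma(x,y)\le CG(x-y).\tag{2}$$
In particular $\operatorname{Var}(g,\sigma)\le(g,\Sigma g)$. Taking $g$ to be the indicator of a box and using (F3) gives
$$S(x)\le CG(x).\tag{3}$$

### 2.2 Currents

Let $\Lambda$ be a box and $\mathfrak g$ a ghost vertex with $\sigma_{\mathfrak g}=1$. The edge set $E$ consists of the edges of $\Lambda$, with coupling $J_e=\beta$, and some edges to $\mathfrak g$ with positive couplings. For $H\subset E$, let $\langle\cdot\rangle_H$ be the Ising measure with edges $H$, and put $m_H(v)=\langle\sigma_v\rangle_H$. For $D\subset\Lambda$, let $H-D$ be the set of edges of $H$ with no endpoint in $D$. Thus $m_{H-D}=0$ on $D$.

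A current $\mathbf n\in\mathbb N^H$ has weight $\prod_eJ_e^{\mathbf n_e}/\mathbf n_e!$. Its sources are the vertices of odd degree. Let $\mathbf P^B_H$ be the resulting law on currents with source set $B$, and let $Z_H$ be the total weight of sourceless currents.

Let $H\subset H'$, and take independent currents with laws $\mathbf P^\emptyset_H$ and $\mathbf P^B_{H'}$. The *$H$-clusters* are the components formed by the edges of $H$ on which the sum of the currents is positive. Give the cluster of $\mathfrak g$ the sign $+$, and give the other clusters independent fair signs. Call the resulting spin field $\eta$. The switching lemma [A, ADS] says that, for $I\subset\Lambda$,
$$\langle\sigma_B\rangle_{H'}\,\mathbf E[\eta_I]=\langle\sigma_I\rangle_H\langle\sigma_I\sigma_B\rangle_{H'},\tag{4}$$
where $\sigma_I=\prod_{v\in I}\sigma_v$. By linearity, for every function $\Phi$,
$$\langle\sigma_B\rangle_{H'}\,\mathbf E[\Phi(\eta)]=\langle\sigma'_B\,\Phi(\sigma\sigma')\rangle_{H\otimes H'}.\tag{5}$$

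### 2.3 Backbones

We recall the expansion of [A, AF]. Order the edges, with ghost edges last. Let $\omega$ be a walk with vertices $\omega_0,\dots,\omega_k$ and edges $e_1,\dots,e_k$. Write $|\omega|=k$, $\omega_*=\omega_k$ and
$$\bar\omega=\{e:\ e\ni\omega_{i-1}\text{ and }e\preceq e_i\text{ for some }i\}.$$
If $e_i\in H\setminus\overline{\omega[0,i-1]}$ for all $i$, put
$$\rho_H(\omega)=\prod_i\tanh J_{e_i}\cdot\Big(\frac{Z_{H\setminus\bar\omega}}{Z_H}\prod_{e\in\bar\omega\cap H}\cosh J_e\Big).$$
Otherwise put $\rho_H(\omega)=0$. Walks of positive weight repeat no edge. By the definition, concatenated walks satisfy
$$\rho_H(\omega\omega')=\rho_H(\omega)\,\rho_{H\setminus\bar\omega}(\omega').\tag{6}$$

The backbone of a current with sources $\{u,v\}$ starts at $u$. After an initial segment $\omega$, it takes the first odd edge at $\omega_*$ outside $\bar\omega$. It stops on reaching $v$. Under $\mathbf P^{uv}_H$ it equals $\omega$ with probability $\rho_H(\omega)/\langle\sigma_u\sigma_v\rangle_H$. Given this event, the current on $H\setminus\bar\omega$ has law $\mathbf P^\emptyset_{H\setminus\bar\omega}$. In particular,
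$$\langle\sigma_u\sigma_v\rangle_H=\sum_{\omega\text{ from }u,\text{ stopped on first reaching }v}\rho_H(\omega).\tag{7}$$

The bracket in the definition of $\rho_H$ is nonincreasing in each $J_e$. Indeed, its logarithmic derivative is $\tanh J_e-\langle\sigma_e\rangle_H$ for $e\in\bar\omega$, and $\langle\sigma_e\rangle_{H\setminus\bar\omega}-\langle\sigma_e\rangle_H$ otherwise. Both are nonpositive by Griffiths' inequality. Hence
$$\rho_H(\omega)\le\rho_{H'}(\omega)\qquad\text{if }H'\subset H\text{ contains the edges of }\omega.\tag{8}$$

Call a walk *free* if it avoids $\mathfrak g$. We need three consequences of (6)–(8).

**(B1)** Let $\Pi$ be a family of free walks from $u$, none a proper initial segment of another. By (6) and (7),
$$\sum_{\pi\in\Pi}\rho_H(\pi)\,m_{H\setminus\bar\pi}(\pi_*)\le m_H(u).$$

**(B2)** If $H'$ is obtained from $H$ by deleting edges at a vertex $u\in\Lambda$, then
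$$m_H(w)\le m_{H'}(w)+\langle\sigma_w\sigma_u\rangle_H\,m_H(u).$$
To see this, expand $m_H(w)$ by (7). Apply (8) to the walks avoiding $u$, and cut the others at their first visit to $u$.

**(B3)** *Changing the temperature.* Let $|\beta-\beta_c|\le t\le\beta_c/2$, with $t>0$. Let $\rho^t_H$ be the weight with ghost edges removed and all couplings equal to $\beta_c-t$. It also satisfies (6). By monotonicity of the bracket, every free walk satisfies
$$\rho_H(\omega)\le e^{C_0t|\omega|}\rho^t_H(\omega).$$
Moreover, uniformly in $H$,
$$\sum_{\omega:u\to v}\rho_H^t(\omega)\le CG(u-v)e^{-c\sqrt t|u-v|},\qquad \sum_{\omega\text{ from }u}\rho^t_H(\omega)\le C/t.\tag{9}$$
The first sum allows repeated visits to $v$. To bound it, use (7) and (F2) up to the first visit. There follow at most $d$ loops at $v$, each of total weight at most $2d$. The second bound follows by summing over $v$.

## 3. Estimates at zero field

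In Sections 3 and 4 we take $h=0$, $\beta=\beta_c+\varepsilon$ and $m=M(\beta,0)$. Set
$$L=\varepsilon^{-1/2},\qquad T=\lceil L^2\rceil,\qquad N=\lceil\log^2L\rceil,\qquad R=\lceil NL\rceil,\qquad\kappa=\tfrac1{20}.$$
By (F1), $m^2T\asymp1$. We take $L$ large, and $o(\cdot)$ refers to $L\to\infty$, uniformly in everything else. Note that $\log R=o(N)$.

Let $n\ge T$ be a power of $2$, and put $x=40nRe_1$.

**Proposition 3.** *For large $L$ and all such $n$, we have $S(x)\le Ce^{-cNn}$. Consequently $\xi(\beta,0)\le CL$.*

Let $\Omega=\Lambda_{2|x|}(0)$. Let $E$ describe plus boundary conditions on a box $\Lambda\supset\Lambda_{3|x|}(0)$, so the exterior of $\Lambda$ is identified with $\mathfrak g$. By convergence to the plus state and (3), we can choose $\Lambda$ so large that, for $u,v\in\Omega$,
$$m\le m_E(u)\le2m,\qquad\langle\sigma_u\sigma_v\rangle_E\le2m^2+CG(u-v),\qquad\sum_{w\in\Omega}\big(m_E(w)^2-m^2\big)\le1.\tag{10}$$
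We also require the law of $\sigma|_\Omega$ to be at most twice its law in the plus state.

Let $(\mathbf n,\mathbf n')$ have law $\mathbf P=\mathbf P_E^{0x}\otimes\mathbf P_E^\emptyset$. Let $\gamma$ be the backbone of $\mathbf n$, with vertex set $V$. Let $\mathcal C\supset V$ be the $E$-cluster of $0$. Define
$$\mathbf Q[\,\cdot\,]=\langle\sigma_0\sigma_x\rangle_E\,\mathbf P[\,\cdot\,,\ \mathfrak g\notin\mathcal C].$$
By (4) with $I=\{0\}$, the total mass of $\mathbf Q$ is $\langle\sigma_0;\sigma_x\rangle_E$.

### 3.1 Gaussian bounds

Call $f\ge0$ *admissible* if it is supported in $\Omega$ and $\|Gf\|_\infty\le c_0$, where $c_0\le1$ is a small constant. Put $\mathcal E(f)=\|f\|_2^2+m^2(f,Gf)$.

**Lemma 4.** *For admissible $f$, we have $\langle e^{\pm(f,\sigma\sigma'-m^2)}\rangle_{E\otimes E}\le4e^{C\mathcal E(f)}$.*

*Proof.* At the cost of a factor $4$, we may work in the plus state. With $\phi=\sigma-m$ and $\phi'=\sigma'-m$, the exponent is
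$$\pm\big(m(f,\phi+\phi')+(f\phi,\phi')\big).$$
This is affine in each of $\phi$ and $\phi'$. By (2), applied twice, the expectation can only increase if we replace them by independent centred Gaussian fields on $\Omega$ with covariance $\Sigma$.

By Cauchy–Schwarz, the Gaussian expectation is at most
$$e^{2m^2(f,\Sigma f)}\prod_i(1-4\lambda_i^2)^{-1/4},$$
where the $\lambda_i$ are the eigenvalues of $\Sigma\operatorname{diag}(f)$. For small $c_0$ we have $|\lambda_i|\le\|\Sigma f\|_\infty\le1/4$. Finally,
$$\sum_i\lambda_i^2=\sum_{u,v}f(u)f(v)\Sigma(u,v)^2\le C\|f\|_2^2,$$
because $G^2$ is summable for $d\ge5$. ∎

Define the *defect* caused by $\mathcal C$ as
$$\psi(w)=1_{\mathcal C}(w)+\big(m^2-m_{E-\mathcal C}(w)^2\big)_+.$$

**Lemma 5.** *For admissible $f$, we have $\mathbf Q[e^{(f,\psi)}]\le Ce^{C\mathcal E(f)}$.*

*Proof.* Given $\mathcal C\not\ni\mathfrak g$, the currents on $E-\mathcal C$ are independent and sourceless. With probability $1/2$, the cluster $\mathcal C$ receives the sign $-$. On that event, (4) shows that $\eta_w$ has conditional mean $m_{E-\mathcal C}(w)^2-1_{\mathcal C}(w)$. Jensen's inequality and (5) give
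$$\tfrac12\mathbf Q\big[e^{(f,\,1_{\mathcal C}+m^2-m_{E-\mathcal C}^2)}\big]\le\big\langle\sigma_0'\sigma_x'e^{-(f,\sigma\sigma'-m^2)}\big\rangle_{E\otimes E}\le4e^{C\mathcal E(f)}.$$
We have $\psi\le1_{\mathcal C}+m_E^2-m_{E-\mathcal C}^2$ and $f\le1$. By (10), $(f,\psi)$ therefore exceeds the exponent on the left by at most $1$. ∎

### 3.2 Magnetisation next to a deleted set

Call $A\subset\mathbb Z^d$ *$K$-thin* if $|A\cap\Lambda_r(w)|\le Kr^{2+\kappa}$ for all $w$ and all $r\ge1$. Since $d-2>2+\kappa$, a dyadic sum shows that such a set satisfies
$$\sum_{y\in A}(s+|y-w|)^{2-d}\le CKs^{4+\kappa-d}\quad(s\ge1),\qquad\|G1_A\|_\infty\le CK.\tag{11}$$

Call a time $j\ge1$ of a walk *$K$-crowded* if $\sum_{i<j}[\omega_i-\omega_j]^{-2-\kappa}>K$, where $K\ge2$.

**(T)** *Suppose a free walk has $k$ steps, repeats no edge, and has at most $k/2$ crowded times. Then it contains a $CK$-thin set of at least $k/(8d)$ vertices.*

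Indeed, let $I$ be the set of uncrowded times. Then $\sum_{i,j\in I}[\omega_i-\omega_j]^{-2-\kappa}\le(2K+1)|I|$. So at least half of the $j\in I$ satisfy $\sum_{i\in I}[\omega_i-\omega_j]^{-2-\kappa}\le4K+2$. Their positions form a $CK$-thin set, and each vertex occurs at most $2d$ times.

By (9) we also have, for all $H$ and $u$,
$$\sum_{\omega\text{ from }u}\rho_H^\varepsilon(\omega)\le C_1T,\qquad\sum_{\omega\text{ from }u}\rho^\varepsilon_H(\omega)\,[\omega_*-u]^{-2-\kappa}\le C.\tag{12}$$

**Lemma 6.** *There is $c_1>0$ such that the following holds. If $D\subset\Lambda$, $y\in D$, $|y|\le|x|$ and $H=E-D$, then*
$$2c_1m\le\sum_{w\in D\cap\Lambda_R(y)}G(y-w)\sum_{v\sim w}m_H(v)+\frac1T\sum_{w\in\Lambda_R(y)}G(y-w)\big(m-m_H(w)\big)_+.$$

*Proof.* Let $\omega$ consist of the first $T$ steps of the backbone under $\mathbf P_E^{y\mathfrak g}$. It stays in $\Omega$. By (6), (7), (10) and (B3), for $j\le T$,
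$$\Pr[\omega[0,j]=\pi]=\rho_E(\pi)\frac{m_{E\setminus\bar\pi}(\pi_*)}{m_E(y)}\le2\rho_E(\pi)\le C\rho_E^\varepsilon(\pi).\tag{13}$$
By (9), the walk leaves $\Lambda_R(y)$ with probability at most $CRe^{-cN}=o(1)$. Cutting $\omega[0,j]$ at time $i$ and using (12) gives
$$\mathbf E\sum_{i<j\le T}[\omega_i-\omega_j]^{-2-\kappa}\le CT.$$
Apply Markov's inequality and (T), with $K$ a large constant. With probability at least $1/2$, the walk stays in $\Lambda_R(y)$ and contains a $C$-thin set $A$ with $|A|\ge T/(8d)$. Call this event $\mathcal G$.

Put $H_j=H\setminus\overline{\omega[0,j]}$ and $\mu_j=m_{H_j}(\omega_j)$. The set $H_{j+1}$ is obtained from $H_j$ by deleting edges at $\omega_j$. Iterating (B2) gives
$$m_H(\omega_k)\le\sum_{j\le k}\langle\sigma_{\omega_k}\sigma_{\omega_j}\rangle_E\,\mu_j.$$
On $\mathcal G$, sum this over the vertices of $A$. By (10), (11) and $m^2T\le C$, we get $\sum_{w\in A}m_H(w)\le C\sum_j\mu_j$. Thus, on $\mathcal G$,
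$$\frac{Tm}{8d}\le C\sum_{j=0}^T\mu_j+\sum_{j=0}^T\big(m-m_H(\omega_j)\big)_+.\tag{14}$$
By (13) and (9), the last sum, multiplied by $1_{\mathcal G}$, has expectation at most
$$C\sum_{w\in\Lambda_R(y)}G(y-w)\big(m-m_H(w)\big)_+.$$

It remains to bound $\mathbf E[\mu_j1_{\mathcal G}]$. If $\omega_j\in D$, then $\mu_j=0$. Otherwise write $\omega[0,j]=\pi\pi'$, where $\pi$ ends with the last step from a vertex $w\in D$ to a vertex $v\notin D$. Since $\pi'$ avoids $D$, (6) and (8) give
$$\rho_E(\pi\pi')\le\rho_E(\pi)\,\rho_{H\setminus\bar\pi}(\pi').$$
For fixed $j$ and $\pi$, all the walks $\pi'$ have the same length. So (B1) gives
$$\sum_{\pi'}\rho_{H\setminus\bar\pi}(\pi')\,\mu_j\le m_{H\setminus\bar\pi}(v)\le m_H(v).$$
Summing over $\pi$ with (13) and (9) yields
$$\mathbf E[\mu_j1_{\mathcal G}]\le C\sum_{w\in D\cap\Lambda_R(y)}G(y-w)\sum_{v\sim w}m_H(v).$$
Take expectations in (14) on $\mathcal G$ and divide by $T$. ∎

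### 3.3 Backbone pieces are regular

Let $b=\lfloor\delta N\rfloor$, where $\delta\le1/2$ is a small constant. Let $p$ be the law of a sum of $b$ independent uniform variables on $\{T,\dots,2T-1\}$. Choose $T_0$ maximising $p$. Then
$$bT\le T_0\le2bT\le R^2,\qquad p(T_0)\ge1/(bT).$$

A *piece* is a free walk stopped when it has made $T_0$ steps or has reached distance $R$ from its start, whichever comes first. An *$s$-cube* is a cell $sz+[0,s)^d$ with $z\in\mathbb Z^d$. Call a piece *regular* if:

1. it has $T_0$ steps;
2. it contains a $K_1$-thin set of $\lceil T_0/(8d)\rceil$ vertices;
3. for every dyadic $s\le2R$, it meets at most $K_1T_0s^{-3/2}$ of the $s$-cubes.

Note that $T_0s^{-3/2}\ge L^{1/3}$ for all $s\le2R$.

**Lemma 7.** *For suitable constants $\delta$ and $K_1$, and for all $H$ and $u$, the irregular pieces from $u$ have total $\rho_H$-weight at most $e^{-cN}$.*

*Proof.* For walks of at most $T_0$ steps, (B3) gives $\rho_H\le e^{4C_0b}\rho_H^\varepsilon$.

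*Condition 1.* By (9), the pieces that reach distance $R$ have weight at most $e^{4C_0b}CRe^{-cN}$. Fix $\delta$ so small that this is at most $e^{-c'N}$.

*Condition 2.* Fix a walk $\omega$ with at most $2bT$ steps, and put
$$W=\Big\{w:\sum_i[\omega_i-w]^{-2-\kappa}>1\Big\}.$$
Summing the defining inequality over $W$ gives $|W|\le CbT|W|^{1-(2+\kappa)/d}$. By (1),
$$\|G1_W\|_\infty\le C(bT)^{2/(2+\kappa)}=o(T).$$

For a continuation $\omega'$, let $k(\omega')$ be the number of $K$-crowded times of $\omega\omega'$ after time $|\omega|$. At such a time, either the walk is in $W$, or the earlier points of $\omega'$ contribute more than $K-1$ to the crowding sum. Cutting $\omega'$ at the relevant times and using (9) and (12) gives
$$\sum_{\omega'}\rho^\varepsilon_{H\setminus\bar\omega}(\omega')\,k(\omega')\le\big(o(1)+C/K\big)T^2.$$
For $a>0$ and $0\le r\le2$ we have $e^{ar}\le1+e^{2a}r$. Hence, if $K=K(a)$ and $L$ are large,
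$$\frac1T\sum_{T\le|\omega'|<2T}\rho^\varepsilon_{H\setminus\bar\omega}(\omega')\,e^{ak(\omega')/T}\le2C_1.$$
Iterate this $b$ times using (6). If $\operatorname{cr}(\omega)$ denotes the number of crowded times, we obtain
$$\sum_\omega p(|\omega|)\,\rho_H^\varepsilon(\omega)\,e^{a\operatorname{cr}(\omega)/T}\le(2C_1)^b.$$
So the walks with $|\omega|=T_0$ and $\operatorname{cr}(\omega)>T_0/2$ have $\rho_H$-weight at most
$$bT\,\big(2C_1e^{4C_0-a/2}\big)^b.$$
For a large constant $a$, this is at most $e^{-cN}$. The other walks of length $T_0$ satisfy condition 2 by (T).

*Condition 3.* For bounded $s$ the condition is automatic once $K_1$ is large. For larger $s$, use (B3) with $t=s^{-3/2}\ge\varepsilon$. Cut the walk whenever it reaches distance $s$ from the previous cut. By (9), the possible complete segments from a given point have total $\rho^t$-weight at most $Cse^{-cs^{1/4}}\le e^{-C_0-1}$.

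Walks of length $T_0$ with at least $\lceil tT_0\rceil$ complete segments therefore have $\rho_H$-weight at most
$$e^{C_0tT_0}\,e^{-(C_0+1)tT_0}\,C/t\le CL^2e^{-L^{1/3}}.$$
Every other walk meets at most $3^d\lceil tT_0\rceil$ of the $s$-cubes. Summing over dyadic $s$ finishes the proof. ∎

### 3.4 Coarse-graining

**Lemma 8.** *There is a family $\mathcal Y$ of at most $R^{Cn}$ subsets of $\Lambda_{33nR}(0)$ such that every nearest-neighbour path from $0$ to $x$ contains some $Y\in\mathcal Y$. Each $Y$ consists of $n$ points at mutual distance at least $10R$, and*
$$|Y\cap\Lambda_r(w)|\le(r/R)^2\qquad\text{for all }w\text{ and all }r\ge R.\tag{15}$$

*Proof.* Put $g_j=\lceil10R(3/2)^j\rceil$, $D_0=0$ and $D_j=2D_{j-1}+g_j$. Then $D_j\le33\cdot2^jR$.

Let $\pi$ be a path from $u$ that reaches distance $D_j$. We define a set $Y_j(\pi)$ of its vertices recursively, starting from $Y_0(\pi)=\{u\}$. For $j\ge1$, stop $\pi$ when it first reaches distance $D_j$. Let $\pi'$ be the part of the stopped path from its last visit to distance $D_j-D_{j-1}$ onwards. Set
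$$Y_j(\pi)=Y_{j-1}(\pi)\cup Y_{j-1}(\pi').$$
The two sets in this union are at distance at least $g_j$. For $n=2^k$, let $\mathcal Y$ consist of all the sets $Y_k(\pi)$ with $u=0$.

The number $a_j$ of possible sets $Y_j$ from a given start satisfies $a_j\le(2D_j+1)^da_{j-1}^2$. This gives $\log a_k\le Cn\log R$.

For (15), let $j\ge1$ be minimal with $g_j>2r$. A box of radius $r$ contains at most $2^{j-1}$ points of $Y$. Since $2<(3/2)^2$, we have $2^{j-1}\le(r/R)^2$. ∎

## 4. Proof of Proposition 3

Call an event *negligible* if its $\mathbf Q$-mass is at most $Ce^{-cNn}$. Since $\log R=o(N)$, a union of $R^{Cn}$ uniformly negligible events is negligible. Under $\mathbf Q$ the backbone is free. By Lemma 8, it suffices to fix $Y\in\mathcal Y$ and show that $\{Y\subset V\}$ is negligible.

### Step 1. Most points of $Y$ see little defect

Call $z\in Y$ *calm* if $\sum_{w\in\Lambda_{3R}(z)}\psi(w)\le N^3R^{d/2}$. Let
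$$f=R^{-d/2}\sum_{z\in Y}1_{\Lambda_{3R}(z)}.$$
By (1) and (15), $\|Gf\|_\infty\le CR^{2-d/2}$. So $f$ is admissible, and $\mathcal E(f)\le Cn(1+m^2R^2)\le CN^2n$. If $n/4$ points are not calm, then $(f,\psi)\ge N^3n/4$. This is negligible by Lemma 5.

Now let $z$ be calm, $D\subset\mathcal C$ and $y\in D\cap\Lambda_{2R}(z)$. The function $(1-m_{E-D}/m)_+$ is at most $\min(1,\psi/m^2)$. By (1), the last term in Lemma 6 is at most
$$\frac{Cm}T\big(m^{-2}N^3R^{d/2}\big)^{2/d}=m\,L^{4/d-1+o(1)}=o(m).$$
Therefore
$$c_1m\le\sum_{w\in D\cap\Lambda_R(y)}G(y-w)\sum_{v\sim w}m_{E-D}(v).\tag{16}$$

### Step 2. Many points of $Y$ have a regular piece

For $z\in Y$, let $\tau_z$ be the first time $i$ such that
$$\gamma_i\in\Lambda_R(z)\qquad\text{and}\qquad m_{E\setminus\overline{\gamma[0,i]}}(\gamma_i)\ge R^{-4}.$$

This time exists if $z\in V$ is calm. Indeed, (16) with $D=V$ and $y=z$ gives $w\in V\cap\Lambda_R(z)$ and a neighbour $v\notin V$ with $m_{E-V}(v)\ge cR^{-3}$. Let $i$ be the first visit to $w$. Then $E\setminus\overline{\gamma[0,i]}$ contains $E-V$ and the edge $wv$. By Griffiths' inequality, its magnetisation at $w$ is at least $cR^{-3}\tanh\beta\ge R^{-4}$.

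The *piece of $z$* is the piece of $\gamma$ that starts at time $\tau_z$. It lies in $\Lambda_{2R}(z)$, which does not contain $x$. Different pieces occupy disjoint time intervals, so we can number them in order of occurrence.

Fix $n/4$ of these numbers and suppose that the corresponding pieces are irregular. Cut $\gamma$ at both ends of each of these pieces, and sum over the parts using (6), starting from the last part.

- The final part, ending at $x$, has total weight at most $1$ by (7).
- Each irregular piece has total weight at most $e^{-cN}$ by Lemma 7.
- Each part leading up to a chosen piece ends at a stopping time, at which the magnetisation is at least $R^{-4}$. By (B1), it has total weight at most $R^4$.

Hence the event that at least $n/4$ pieces are irregular has mass at most $2^n(R^4e^{-cN})^{n/4}$, which is negligible.

By a further union bound, it now suffices to fix $Y'\subset Y$ with $|Y'|=n/2$ and treat the event
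$$\mathcal A=\{\text{every }z\in Y'\text{ is calm and has a regular piece}\}.$$
In each of these pieces, choose a thin set as in condition 2 by a fixed rule. Let $A$ be their union. It depends only on $\gamma$. Its size is deterministic, and
$$|A|\asymp nT_0,\qquad m^2|A|\asymp Nn.\tag{17}$$
The set $A$ is $C$-thin. Indeed, a box of radius $r\le R$ meets at most one piece. For $r\ge R$, (15) bounds the number of points of $A$ in the box by $9(r/R)^2T_0\le9r^2$.

### Step 3. The cluster is sparse around $A$

Let $s\le2R$ be dyadic. Let $a_s(w)$ count the points of $A$ in the $3^d$ $s$-cubes equal or adjacent to the one containing $w$. Then
$$|A\cap\Lambda_s(w)|\le a_s(w)\le|A\cap\Lambda_{2s}(w)|.$$
By thinness, (1) and (11),
$$\|a_s\|_\infty\le Cs^{2+\kappa},\qquad\|a_s\|_1=(3s)^d|A|,\qquad\|Ga_s\|_\infty\le Cs^{4+\kappa}.$$
Let $s_0$ be a large dyadic constant. For $s>s_0$, the function $f_s=s^{-4-4\kappa}a_s$ is admissible. Since $m^2s^2\le s^\kappa$, it satisfies $\mathcal E(f_s)\le Cs^{d-6-6\kappa}|A|$.

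We claim that on $\mathcal A$, outside a negligible event,
$$\sum_{w\in\mathcal C}a_s(w)\le s^{d-2-\kappa}|A|\qquad\text{for all dyadic }s\in(s_0,2R].\tag{18}$$
Failure at scale $s$ implies $(f_s,\psi)>s^{d-6-5\kappa}|A|$. For each fixed possible value of the function $a_s$, Lemma 5 bounds the mass of this event by
$$C\exp\big(-\tfrac12s^{d-6-5\kappa}|A|\big)\le C\exp\big(-\tfrac12s^{-5/4}|A|\big).$$

We now count the possible functions $a_s$. The piece of $z$ meets a connected family of at most $k=K_1T_0s^{-3/2}$ cubes, one of which meets $\Lambda_R(z)$. There are at most $R^CC^k$ such families. For each, there are at most $(s^d+1)^k$ choices for the numbers of selected points in its cubes. Since $k\ge L^{1/3}$, the number of possible functions is at most
$$\exp\big(C|A|s^{-3/2}\log s\big).$$
For large $s_0$, failure at scale $s$ thus has mass at most $C\exp(-\frac14s^{-5/4}|A|)$. Since $s^{-5/4}|A|\ge L^{1/2}Nn$, summing over $s$ proves the claim.

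Summing (18) over scales gives
$$\sum_{y\in A}\ \sum_{w\in\mathcal C:\ s_0<|w-y|\le R}G(y-w)\le Cs_0^{-\kappa}|A|.$$
Let $V\subset D\subset\mathcal C$, and sum (16) over $y\in A$. Since $m_{E-D}\le2m$ on $\Omega$, we can fix $s_0$ so large that the pairs with $|w-y|>s_0$ contribute at most $c_1m|A|/2$. For the other pairs we use $G1_A\le C$. We conclude that, when $\mathcal A$ and (18) hold,
$$c_2m|A|\le\sum_{w\in D:\ \operatorname{dist}(w,A)\le s_0}\ \sum_{v\sim w}m_{E-D}(v)\qquad\text{for every }D\text{ with }V\subset D\subset\mathcal C.\tag{19}$$

### Step 4. Such a cluster is unlikely to avoid the ghost

Condition $\mathbf P$ on a free backbone $\gamma$ whose pieces at $Y'$ are regular, and call the result $\mathbf P_\gamma$. Since $\sum_\gamma\rho_E(\gamma)\le1$, it suffices to show that
$$\mathbf P_\gamma[\mathfrak g\notin\mathcal C\text{ and (19) holds}]\le Ce^{-cNn}.\tag{20}$$
Put $H=E\setminus\bar\gamma$. Under $\mathbf P_\gamma$, the currents $\mathbf n|_H$ and $\mathbf n'$ are independent, with laws $\mathbf P^\emptyset_H$ and $\mathbf P_E^\emptyset$.

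Let $F$ be the $(s_0+1)$-neighbourhood of $A$. Then $|F|\asymp|A|$ and $\|G1_F\|_\infty\le C$. Let $U$ be the set of vertices of $F$ that are endpoints of edges of $\bar\gamma$. It contains $V\cap F$. For each $u\in U\setminus V$, choose an edge $e_u\in\bar\gamma$ joining $u$ to $V$. These edges are distinct.

Condition on $\mathbf n$, on $\mathbf n'|_H$, and on the parities of $\mathbf n'$ on $\bar\gamma$. The events $\{\mathbf n'(e_u)>0\}$ are then independent, with probabilities $p_u\ge1-1/\cosh\beta$. Let $\theta$ be a small constant, and mark vertices of $U$ as follows, using independent coins.

- Mark $u\in U\cap V$ with probability $\theta$.
- Mark $u\in U\setminus V$ if $\mathbf n'(e_u)>0$ and a coin of bias $\theta/p_u$ succeeds.

The marks are independent Bernoulli($\theta$) variables, independent of the currents on $H$. Let $X$ be the union of the $H$-clusters of the marked vertices. By construction, $X\subset\mathcal C$.

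**Claim A.** *For a constant $C_2$ independent of $\theta$,*
$$\mathbf P_\gamma\big[\mathfrak g\notin X,\ |X\cap F|>C_2\theta|F|\big]\le4e^{-\theta^2|F|}.$$

An $H$-cluster with $k$ points in $F$ contains a mark with probability at most $\theta k$. For $r\ge0$ we have
$$1+r(e^r-1)\le1+2\sinh^2r=\cosh2r.$$
Take the product over the $H$-clusters $\mathcal K\not\ni\mathfrak g$ and use (5):
$$\mathbf E_\gamma\big[e^{\theta|X\cap F|}1_{\mathfrak g\notin X}\big]\le\mathbf E_\gamma\prod_{\mathcal K\not\ni\mathfrak g}\cosh\big(2\theta|\mathcal K\cap F|\big)\le\big\langle e^{(2\theta1_F,\sigma\sigma')}\big\rangle_{H\otimes E}.$$
Expanding the exponential and applying Griffiths' inequality, we may replace $H$ by $E$. For small $\theta$, the function $2\theta1_F$ is admissible. Lemma 4 then gives the bound $4\exp(2\theta m^2|F|+C\theta^2|F|)$. For large $L$ we have $m^2\le\theta$, and Markov's inequality proves the claim.

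**Claim B.** *We have*
$$\mathbf E_\gamma\Big[1_{\mathfrak g\notin X}\exp\Big(\theta\sum_{u\in U}m_{H-X}(u)^2\Big)\Big]\le1.$$

Condition on the source set $B$ of $\mathbf n'|_H$. List the vertices of $U$ as $u_1,u_2,\dots$. Let $X_i$ be the union of the $H$-clusters of the marked vertices among $u_1,\dots,u_i$. Reveal the marks and the sets $X_i$ in order.

Suppose $\mathfrak g\notin X_{i-1}$, and put $H'=H-X_{i-1}$ and $B'=B\setminus X_{i-1}$. Given what has been revealed, the currents on $H'$ have law $\mathbf P^\emptyset_{H'}\otimes\mathbf P_{H'}^{B'}$. By (4) and Griffiths' inequality, $u_i$ is joined to $\mathfrak g$ in $H'$ with probability
$$m_{H'}(u_i)\,\frac{\langle\sigma_{u_i}\sigma_{B'}\rangle_{H'}}{\langle\sigma_{B'}\rangle_{H'}}\ge m_{H'}(u_i)^2.$$
It is marked independently with probability $\theta$. Hence
$$1_{\mathfrak g\notin X_i}\exp\Big(\theta\sum_{j\le i}m_{H-X_{j-1}}(u_j)^2\Big)$$
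is a supermartingale. Since $m_{H-X_{j-1}}\ge m_{H-X}$, the claim follows.

We now prove (20). Suppose that $\mathfrak g\notin\mathcal C$, that (19) holds, and that $|X\cap F|\le C_2\theta|F|$. Take $D=V\cup X$ in (19). The terms with $w\in X$ contribute at most $4dm\,C_2\theta|F|$. Fix $\theta$ so small that this is at most $c_2m|A|/2$.

Each remaining nonzero term has $w\in V\setminus X$ and $v\notin D$, with $w,v\in F$. Every edge of $\bar\gamma$ meets $V$, so $E-D\subset H-X$. There are two cases.

- If $wv\in\bar\gamma$, then $v\in U$ and $m_{H-X}(v)\ge m_{E-D}(v)$.
- Otherwise $wv\in H-X$. Then $w\in U$ and $m_{H-X}(w)\ge\tanh\beta\cdot m_{E-D}(v)$.

Each vertex of $U$ is used at most $2d$ times, so $\sum_{u\in U}m_{H-X}(u)\ge cm|A|$. Since $|U|\le C|A|$, Cauchy–Schwarz and (17) give
$$\sum_{u\in U}m_{H-X}(u)^2\ge cm^2|A|\ge c'Nn.$$
By Claims A and B, the probability in (20) is at most $4e^{-\theta^2|F|}+e^{-c'\theta Nn}$. This proves (20).

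Thus $\langle\sigma_0;\sigma_x\rangle_E\le Ce^{-cNn}$ for all large $\Lambda$, and the same bound holds for $S(x)$. Since $Nn\ge|x|/(80L)$, letting $n\to\infty$ gives $\xi\le CL$. ∎

## 5. Proofs of Theorem 1 and Corollary 2

### Magnetisation

On a torus, GHS gives $\partial_\beta M\le2dM\,\partial_hM$. Put $M_0=M(\beta,h)$ and $\varphi(s)=M(\beta-s,h+2dM_0s)$. Then $\varphi'\ge2d(M_0-\varphi)\,\partial_hM$ and $\varphi(0)=M_0$, so $\varphi\ge M_0$. Passing to $\mathbb Z^d$ gives the extrapolation inequality of [AF, ABF]:
$$M(\beta,h)\le M\big(\beta',\,h+2d(\beta-\beta')M(\beta,h)\big)\qquad(0<\beta'\le\beta).\tag{21}$$
For $\beta>\beta_c$, (21) and (F1) give $M^3\le C(h+(\beta-\beta_c)M)$. For $\beta\le\beta_c$, monotonicity gives $M^3\le Ch$. In both cases,
$$M\le C/\ell.\tag{22}$$

### Upper bound

We first show that $\xi\le C\ell$. If $h\le|\beta-\beta_c|^{3/2}$, then by monotonicity in $h$ this follows from Proposition 3 when $\beta>\beta_c$, and from (F2) when $\beta<\beta_c$.

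Otherwise put $t=h^{2/3}=\ell^{-2}$. Let $E$ describe a box with free boundary conditions and a ghost edge of coupling $h$ at every vertex. By (4), as in Section 3, $\langle\sigma_0;\sigma_x\rangle_E$ is at most the total weight of the free backbones from $0$ to $x$. (This is the kernel used in [AF, P].)

Let $H$ contain all ghost edges. These edges come last in the order, so $H\setminus\bar\omega$ also contains them when $\omega$ is free. For any edge set $I$ we have $Z_{H\setminus I}/Z_H\ge\prod_{e\in I}e^{-J_e}$. Hence appending a step to $\mathfrak g$ multiplies the weight of a free walk by at least $2^{-2d-1}\tanh h$. By (7) and (22),
$$\sum_{\omega\text{ free, from }u}\rho_H(\omega)\le CM/h\le C/t=:\Theta.$$
Cutting at $j$ times gives $\sum_\omega\rho_E(\omega)\binom{|\omega|}j\le\Theta^{j+1}$, where the sum is over free walks from $0$. Therefore
$$\sum_\omega\rho_E(\omega)\Big(1+\frac1{2\Theta}\Big)^{|\omega|}\le2\Theta.$$
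Use this for walks longer than $k$, and (B3) for the others. In infinite volume we obtain
$$S(x)\le2\Theta e^{-ctk}+Ce^{C_0tk-c\sqrt t|x|}.$$
Taking $k=c'|x|/\sqrt t$ with $c'$ small gives $\xi\le C\ell$.

In all cases, (F3) now gives $S_{j+1}\le e^{-c/\ell}S_j$ for every $j$. Apply this between $j=\lceil|x|/2\rceil$ and $j=|x|$, and use (3). This proves the upper bound of Theorem 1.

### Lower bound

For a large constant $K$, put
$$h_1=(K/\ell)^3,\qquad h_2=h_1+2d|\beta-\beta_c|\,M(\beta_c,h_1).$$
Then $M(\beta,h_2)\ge M(\beta_c,h_1)\ge cK/\ell$. The first inequality follows from (21) if $\beta<\beta_c$, and from monotonicity otherwise. By (22), we can fix $K$ so that
$$M(\beta,h_2)-M(\beta,h)\ge1/\ell,\qquad h\le h_2\le C\ell^{-3}.$$

Add the field $h_2-h$ to the plus state inside a finite box. By GHS, this raises the magnetisation at $0$ by at most $(h_2-h)\chi(\beta,h)$. As the box grows, the perturbed state converges to the unique Gibbs state at $(\beta,h_2)$. Hence $\chi(\beta,h)\ge c\ell^2$.

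By the upper bound, for a small constant $a$, the points with $|x|<a\ell$ or $|x|>\ell/a$ contribute at most half of this lower bound to $\chi$. So (F3) gives
$$S_j\ge c\ell^{2-d}\qquad(j\le a\ell).\tag{23}$$

Given $j\le a\ell$, choose $h'\ge h$ with $\ell(\beta,h')=\max(j/a,\ell_0)$. Apply (23) at $(\beta,h')$ and use monotonicity in the field. This gives $S_j\ge c\max(1,j)^{2-d}$ at $(\beta,h)$.

For larger $j$, put $k=\lfloor a\ell/2\rfloor$. By (3) and (23), $S_{2k}/S_k\ge c$. For $j\ge2k$, log-convexity gives
$$S_j\ge S_{2k}\,(S_{2k}/S_k)^{(j-2k)/k}\ge cj^{2-d}e^{-Cj/\ell}.$$
Finally, $S(x)\ge S_{d|x|}$. This proves Theorem 1. ∎

### Proof of Corollary 2

The statements about $\xi$ and $\chi$ follow directly from Theorem 1.

For the specific heat we follow Sokal's approach [S]. For two independent copies, put $p=(\sigma+\sigma')/2$ and $q=(\sigma-\sigma')/2$. Then
$$\langle\sigma_x\sigma_y;\sigma_u\sigma_v\rangle=2\big\langle(p_xq_y+q_xp_y)(p_uq_v+q_up_v)\big\rangle.$$
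Lebowitz's inequality [L] states that $\langle p_xp_uq_yq_v\rangle\le\langle p_xp_u\rangle\langle q_yq_v\rangle$. The right side equals
$$\big(M^2+\tfrac12S(x-u)\big)\cdot\tfrac12S(y-v).$$
By (3), (22) and $\chi\le C\ell^2$, the sum over edges $uv$ is at most $C(M^2\chi+\sum_wG(w)^2)\le C$.

For the lower bound, every term is nonnegative by Griffiths' inequality. The diagonal term $1-\langle\sigma_0\sigma_{e_1}\rangle^2$ is at least $c$, since each value of $\sigma_0$ has conditional probability at least $c$ given the other spins. ∎

## References

- **[A]** M. Aizenman, Geometric analysis of $\varphi^4$ fields and Ising models, *Comm. Math. Phys.* 86 (1982).
- **[ABF]** M. Aizenman, D. Barsky, R. Fernández, The phase transition in a general class of Ising-type models is sharp, *J. Stat. Phys.* 47 (1987).
- **[ADS]** M. Aizenman, H. Duminil-Copin, V. Sidoravicius, Random currents and continuity of Ising model's spontaneous magnetization, *Comm. Math. Phys.* 334 (2015).
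- **[AF]** M. Aizenman, R. Fernández, On the critical behavior of the magnetization in high-dimensional Ising models, *J. Stat. Phys.* 44 (1986).
- **[DGR]** H. Duminil-Copin, S. Goswami, A. Raoufi, Exponential decay of truncated correlations for the Ising model in any dimension for all but the critical temperature, arXiv:1808.00439.
- **[DP]** H. Duminil-Copin, R. Panis, New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions, arXiv:2404.05700.
- **[EGPS]** D. van Engelenburg, C. Garban, R. Panis, F. Severo, One-arm exponents of the high-dimensional Ising model, arXiv:2510.23423.
- **[FSS]** J. Fröhlich, B. Simon, T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, *Comm. Math. Phys.* 50 (1976).
- **[GLMX]** H. Ge, X. Li, W. Mei, A. Xia, The semi-infinite Ising model revisited: sharpness of the surface phase transition and exponential decay of truncated correlations off criticality, arXiv:2612.03704.
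- **[GPPS]** T. Gunaratnam, C. Panagiotis, R. Panis, F. Severo, Supercritical sharpness for Ising double random currents, arXiv:2610.20583.
- **[GRS]** S. Goswami, P.-F. Rodriguez, F. Severo, On the radius of Gaussian free field excursion clusters, *Ann. Probab.* 50 (2022).
- **[HJK]** U. T. Hansen, J. Jiang, F. R. Klausen, A general coupling for Ising models and beyond, arXiv:2506.10765.
- **[L]** J. Lebowitz, GHS and other inequalities, *Comm. Math. Phys.* 35 (1974).
- **[MM]** A. Messager, S. Miracle-Solé, Correlation functions and boundary conditions in the Ising ferromagnet, *J. Stat. Phys.* 17 (1977).
- **[P]** R. Panis, Mass scaling of the near-critical Ising model in dimensions $d\ge4$, arXiv:2608.24868.
- **[S]** A. Sokal, A rigorous inequality for the specific heat of an Ising or $\varphi^4$ ferromagnet, *Phys. Lett. A* 71 (1979).
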